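\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\mt}{\varnothing}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\LIM}{\operatorname*{LIM}}
\newcommand{\ip}[1]{\langle #1\rangle}
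\newcommand{\qand}{\quad\text{and}\quad}
\newcommand{\qforal}{\quad\text{for all}\ }

\begin{document}

\title[Stability and cohomology]{Stability and cohomology of the non-commutative analytic Toeplitz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non-commutative analytic Toeplitz algebra $\fL_n$ is stable for $2\le n\le\infty$. Every associative product within $\ep<1/6$ of the given one is carried to it by an isomorphism within $2\ep$ of the identity. The reason is that the continuous Hochschild complex of $\fL_n$ has a contracting homotopy of norm at most one, so that $H^m(\fL_n,\fL_n)=0$ for all $m\ge1$. As a consequence, a unital operator algebra which is almost completely isometric to $\fL_n$ is isomorphic to it. For finite $n$, we also obtain a spatial version of stability, and show that quasi-inner automorphisms are inner.
\end{abstract}

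\subjclass[2020]{47L75, 47L55, 46H25}
\keywords{perturbation, Hochschild cohomology, free semigroup algebra, non-commutative disk algebra, commutant lifting}
\maketitle

\section{Introduction}\label{S:intro}

The subject of this paper is the perturbation theory of $\fL_n$, the weakly closed algebra generated by the left regular representation of the free semigroup on $n$ letters. This algebra and its norm closed counterpart $\fA_n$ were introduced by Popescu \cite{Pop2}, and they are the standard non-commutative analogues of $H^\infty$ and the disk algebra. We ask whether a small change in the product of $\fL_n$ can change the algebra. The answer is that it cannot, and the proof computes the Hochschild cohomology of $\fL_n$ in every positive degree.

\subsection*{Perturbations}
A Banach algebra is \textit{stable} if every associative product sufficiently close in norm to the given one yields an isomorphic algebra. The problem of deciding which algebras are stable grew out of the work of Kadison and Kastler \cite{KK}. Johnson \cite{John} and Raeburn and Taylor \cite{RT} showed that $\A$ is stable when the continuous cohomology groups $H^2(\A,\A)$ and $H^3(\A,\A)$ vanish. For nonself-adjoint algebras, stability can fail even in finite dimensions \cite{CD}. Among algebras of analytic functions, the basic positive results are Rochberg's theorem that the disk algebra is stable \cite{Roch} and Jarosz's theorem that $H^\infty$ is stable \cite{Jar}. Both depend on the function theory of one complex variable.

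As far as we know, the question has been open for $\fL_n$ for every $n\ge2$. Theorem~\ref{T:stable} settles it, with a linear estimate whose constants do not depend on $n$. We deduce an Amir--Cambern theorem for $\fL_n$, parallel to the one of Ricard and Roydor \cite{RR} for von Neumann algebras. For $\fA_n$ we obtain less: each small perturbation is isomorphic to a subalgebra of $\fL_n$ close to $\fA_n$. We do not decide whether $\fA_n$ itself is stable.

\subsection*{Cohomology}
Vanishing theorems for operator algebras usually start by averaging over a large self-adjoint subalgebra \cite{SS}, or by using a large supply of projections, as Lance does for nest algebras \cite{Lance}. Neither is available in $\fL_n$, whose only self-adjoint elements are scalars. The closest earlier result known to us is due to Huang and Ma \cite{HM}. They prove a weak Dixmier approximation theorem for the algebras of strongly connected graphs, and deduce in particular that every bounded derivation of $\fA_n$ into $\fL_n$ is inner. Theorem~\ref{T:cohomology} shows that
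\[ H^m(\fL_n,\fL_n)=0=H^m(\fA_n,\fL_n) \qforal m\ge1 .\]
The cochains need not be normal or completely bounded.

Our argument is also an averaging argument. Given a bounded linear map $\Lambda$ on $\fL_n$, we average $L_\mu^*\Lambda(L_\mu a)$ over long words $\mu$. The free semigroup has no invariant mean, so one would expect the limit to depend on $a$ in a complicated way. In fact it is always a right multiplication. The mechanism is the familiar contrast between $\sum_{k<N}L_1^kL_2$, which has norm $\sqrt N$, and $\sum_{k<N}L_1^{k+1}$, which has norm $N$. A randomized version of this example excludes every other possibility. It requires two generators, and has no analogue for $H^\infty$.

\subsection*{Automorphisms}
Davidson and Pitts \cite{DP2} showed that $\Aut(\fL_n)$ is a split extension of the group of conformal automorphisms of the ball by a subgroup of \textit{quasi-inner} automorphisms. To our knowledge, it has not been determined whether these are all inner. In the last section we observe that the same averaging operator shows that they are.

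\section{A review of $\fL_n$}\label{S:review}

Throughout, $2\le n\le\infty$. The Fock space $\F$ has an orthonormal basis $\{\xi_\mu\}$ indexed by the words in $n$ letters, including the empty word $\mt$. Define isometries by
\[ L_\mu\xi_\nu=\xi_{\mu\nu} \qand R_i\xi_\nu=\xi_{\nu i}.\]
The unital algebra generated by the $L_i$ has norm closure $\fA_n$ and weak operator closure $\fL_n$. We use the following facts from \cite{Pop3,DP1}. The algebra $\fL_n$ is the commutant of $\{R_i\}$, its centre is $\bC I$, and $\xi_\mt$ is a separating vector for it. We call $\ip{a\xi_\mt,\xi_\mt}$ the constant term of $a$, and this is a multiplicative functional. The symbol $\A$ will always stand for one of the two algebras $\fA_n$ and $\fL_n$.

Let $P_\mt=I-\sum_iR_iR_i^*$ be the projection onto $\bC\xi_\mt$. If $a\in\A$ has constant term $c$, then $P_\mt(a-cI)=0$. Since $L_i^*R_j=R_jL_i^*+\delta_{ij}P_\mt$, the operator $a_i=L_i^*(a-cI)$ lies in $\fL_n$. It is a polynomial when $a$ is, and so it lies in $\A$. Thus for each letter $i$ we can write
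\begin{equation}\label{E:split}
 a=cI+L_ia_i+a', \quad\text{where } a_i,a'\in\A,\ \ L_i^*a'=0,\ \ P_\mt a'=0 .
\end{equation}

\subsection*{Homogeneous vectors}
Let $\F_\ell$ be the closed span of $\{\xi_\mu:|\mu|=\ell\}$. Its elements are \textit{homogeneous} of degree $\ell$. For $w=\sum w_\mu\xi_\mu$ in $\F_\ell$, the series $L_w=\sum w_\mu L_\mu$ converges in $\fA_n$, and $L_w^*L_w=\|w\|^2I$. We write $w\eta$ for $L_w\eta$. The map $w\otimes\eta\mapsto w\eta$ is an isometry of $\F_\ell\otimes\F$ into $\F$. In particular, products of homogeneous unit vectors are homogeneous unit vectors.

\subsection*{Toeplitz operators}
Let
\[ \T=\{T\in\B(\F): R_i^*TR_j=\delta_{ij}T \text{ for all } i,j\}.\]
This is a weakly closed subspace which contains $L_\mu^*y$ for all $y\in\fL_n$ and all words $\mu$. If $T\in\T$, the vectors $\eta,\eta'$ are homogeneous, and $w,w'\in\F_\ell$, then iterating the defining relation gives
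\begin{equation}\label{E:toeplitz}
 \ip{T(\eta w),\eta'w'}=\ip{T\eta,\eta'}\ip{w,w'} .
\end{equation}

\section{Harmonic maps}\label{S:harmonic}

Fix numbers $p_i>0$, one for each letter, with $\sum_ip_i=1$. For a word $\mu=i_1\dots i_\ell$, let $p_\mu=p_{i_1}\cdots p_{i_\ell}$.

\begin{defn}
For a bounded linear map $\Lambda:\A\to\B(\F)$, set
\[ (E\Lambda)(a)=\sum_i p_iL_i^*\Lambda(L_ia).\]
Say that $\Lambda$ is \textit{harmonic} if $E\Lambda=\Lambda$.
\end{defn}

The operator $E$ is contractive, and its powers are given by
\[ (E^\ell\Lambda)(a)=\sum_{|\mu|=\ell}p_\mu L_\mu^*\Lambda(L_\mu a).\]
Right multiplications are harmonic. The following examples show what must be ruled out in proving a converse.

\begin{eg}\label{Eg:swap}
Let $n=2$, and define $\Lambda$ on polynomials by $\Lambda(I)=0$, $\Lambda(L_{\mu1})=L_{\mu2}$ and $\Lambda(L_{\mu2})=L_{\mu1}$. Then $E\Lambda=\Lambda$. However $\Lambda$ takes the isometry $N^{-1/2}\sum_{k<N}L_1^kL_2$ to an operator of norm $\sqrt N$. So it is unbounded.
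\end{eg}

\begin{eg}
If one allows $n=1$, then $\Lambda(a)=L_1^*a$ is a bounded harmonic map into the Toeplitz operators which is not a right multiplication.
\end{eg}

All of the later results rest on the next theorem.

\begin{thm}\label{T:harmonic}
Let $\Lambda:\A\to\T$ be a bounded harmonic map. Then $\Lambda(I)$ belongs to $\fL_n$, and $\Lambda(a)=a\Lambda(I)$ for all $a\in\A$.
\end{thm}

The proof needs three lemmas. The first is an estimate with the Fej\'er kernel.

\begin{lem}\label{L:fejer}
Let $T\in\T$. Let $g$ and $d$ be homogeneous unit vectors such that $u=gd$ has positive degree. Then for every $N\ge1$,
\[ \Big|\sum_{k=0}^{2N}\Big(1-\frac{|k-N|}N\Big)\ip{T\xi_\mt,u^kg}\Big|\le\|T\| .\]
\end{lem}

\begin{proof}
For $0\le i,j<N$, put $x_j=du^j$ and $y_i=u^{N+i+1}$. Each of these families is orthonormal, as the degrees are distinct. Since $y_i=(u^{N+i-j}g)x_j$, equation \eqref{E:toeplitz} shows that
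\[ \ip{Tx_j,y_i}=\ip{T\xi_\mt,u^{N+i-j}g}.\]
The sum over $i$ and $j$ has modulus at most $N\|T\|$. There are $N-|k-N|$ pairs with $N+i-j=k$, so it remains to divide by $N$.
\end{proof}

Let $z_\mu$, for $|\mu|=\ell$, be independent random variables which are uniformly distributed on the unit circle. By the \textit{random vector of degree $\ell$} we mean the unit vector
\[ w=\sum_{|\mu|=\ell}p_\mu^{1/2}z_\mu\xi_\mu .\]
The next standard estimate allows us to treat repeated copies of $w$ as if they were independent random words, at a cost which does not depend on $\ell$.

\begin{lem}\label{L:moments}
If $\Delta$ is a bounded operator from $\F_\ell^{\otimes m}$ into a Hilbert space, then
\[ \bE\,\|\Delta(w^{\otimes m})\|^2\le m!\sum_{|\mu_1|=\dots=|\mu_m|=\ell}
 p_{\mu_1}\cdots p_{\mu_m}\|\Delta(\xi_{\mu_1}\otimes\dots\otimes\xi_{\mu_m})\|^2 .\]
\end{lem}

\begin{proof}
Expand $w^{\otimes m}$, and collect the terms with the same monomial $z_{\mu_1}\cdots z_{\mu_m}$. Distinct monomials are orthonormal, and each occurs at most $m!$ times. Apply the Cauchy--Schwarz inequality to each group of terms.
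\end{proof}

We can now imitate Example~\ref{Eg:swap} for an arbitrary harmonic map.

\begin{lem}\label{L:orthogonal}
Let $\Lambda:\A\to\T$ be a bounded harmonic map, and let $a\in\A$. Suppose that $b$ and $d$ are finitely supported homogeneous unit vectors with $L_{bd}^*a=0$. Then $\ip{\Lambda(a)\xi_\mt,b}=0$.
\end{lem}

\begin{proof}
Write $\lambda(x)=\Lambda(x)\xi_\mt$, and set
\[ s_\ell=\sum_{|\mu|=\ell}p_\mu\|\lambda(L_\mu a)\|^2\le\|\Lambda\|^2\|a\|^2 .\]
As $\Lambda$ is harmonic, $\sum_{|\sigma|=q}p_\sigma L_\sigma^*\lambda(L_{\sigma\mu}a)=\lambda(L_\mu a)$. Expanding the squares, we find that
\begin{equation}\label{E:martingale}
 \sum_{|\sigma|=q}\sum_{|\mu|=\ell}p_\sigma p_\mu
 \|\lambda(L_{\sigma\mu}a)-L_\sigma\lambda(L_\mu a)\|^2=s_{q+\ell}-s_\ell .
\end{equation}
Hence $s_\ell$ increases to a finite limit $s_\infty$.

Let $w$ be the random vector of degree $\ell\ge1$, and let $u=wbd$. For $j,k\ge0$, define
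\[ c_{jk}(\ell)=\bE\,\ip{\lambda(L_u^jL_wa),u^kwb}.\]
If $|\zeta|=1$, replacing $w$ by $\zeta w$ preserves its distribution and multiplies this inner product by $\zeta^{j-k}$. So $c_{jk}(\ell)=0$ for $j\ne k$. We claim that
\begin{equation}\label{E:diagonal}
 \lim_{\ell\to\infty}c_{kk}(\ell)=\ip{\lambda(a),b} \qforal k\ge0 .
\end{equation}

Since $L_u$ is an isometry and $\Lambda$ is harmonic,
\begin{align*}
 \bE\,\ip{L_u^k\lambda(L_wa),u^kwb}&=\bE\,\ip{L_w^*\lambda(L_wa),b}\\
 &=\sum_{|\mu|=\ell}p_\mu\ip{L_\mu^*\lambda(L_\mu a),b}=\ip{\lambda(a),b}.
\end{align*}
So it is enough to show that $\lambda(L_u^kL_wa)-L_u^k\lambda(L_wa)$ tends to $0$ in mean square. Write $\eta=bd=\sum_{\nu\in S}\eta_\nu\xi_\nu$, where $S$ is a finite set of words of equal length, and let $c=\min_{\nu\in S}p_\nu>0$. Define $\Delta:\F_\ell^{\otimes(k+1)}\to\F$ by
\[ \Delta(w_1\otimes\dots\otimes w_{k+1})=\lambda(L_vL_{w_{k+1}}a)-L_v\lambda(L_{w_{k+1}}a),\]
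where $v=w_1\eta w_2\eta\cdots w_k\eta$. This operator is bounded, because concatenation is isometric on Hilbert space tensor products and $\|L_x\|=\|x\|$ for homogeneous $x$. The vector to be estimated is $\Delta(w^{\otimes(k+1)})$.

Expand each copy of $\eta$ and use the Cauchy--Schwarz inequality. This yields
\[ \|\Delta(\xi_{\mu_1}\otimes\dots\otimes\xi_{\mu_k}\otimes\xi_\mu)\|^2
 \le\sum_\sigma\|\lambda(L_{\sigma\mu}a)-L_\sigma\lambda(L_\mu a)\|^2 ,\]
where $\sigma$ runs over the words $\mu_1\nu_1\cdots\mu_k\nu_k$ with $\nu_1,\dots,\nu_k\in S$. Such a word determines $\mu_1,\dots,\mu_k$, and $p_{\mu_1}\cdots p_{\mu_k}\le c^{-k}p_\sigma$. Therefore Lemma~\ref{L:moments} and \eqref{E:martingale} give
\[ \bE\,\|\Delta(w^{\otimes(k+1)})\|^2\le(k+1)!\,c^{-k}(s_\infty-s_\ell).\]
This proves \eqref{E:diagonal}.

Now fix $N$, and consider
\[ x=\sum_{j=0}^{2N}L_u^jL_wa .\]
We have $L_u^*L_wa=L_{bd}^*a=0$. So the summands have pairwise orthogonal ranges, and $\|x\|=\sqrt{2N+1}\,\|a\|$. Apply Lemma~\ref{L:fejer} with $T=\Lambda(x)$ and $g=wb$, and take the expectation. Only the terms with $j=k$ survive, so that
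\[ \Big|\sum_{k=0}^{2N}\Big(1-\frac{|k-N|}N\Big)c_{kk}(\ell)\Big|\le\sqrt{2N+1}\,\|\Lambda\|\,\|a\| .\]
The weights sum to $N$. Letting $\ell\to\infty$, we obtain
\[ N\,|\ip{\lambda(a),b}|\le\sqrt{2N+1}\,\|\Lambda\|\,\|a\| .\]
Since $N$ is arbitrary, $\ip{\lambda(a),b}=0$.
\end{proof}

\begin{proof}[\textbf{\em Proof of Theorem~\ref{T:harmonic}.}]
Again write $\lambda(a)=\Lambda(a)\xi_\mt$. We first show that
\begin{equation}\label{E:module}
 \lambda(L_ia)=L_i\lambda(a) \qforal a\in\A .
\end{equation}
Let $j\ne i$ be another letter, and let $\gamma$ be a word. Apply Lemma~\ref{L:orthogonal} to $L_ia$, once with $(b,d)=(\xi_\mt,\xi_j)$ and once with $(b,d)=(\xi_{j\gamma},\xi_\mt)$. This shows that $\lambda(L_ia)$ is orthogonal to $\xi_\mt$ and to every $\xi_{j\gamma}$. So it lies in the range of $L_i$. Next apply the lemma to $(L_i+L_j)a$, with $b=(\xi_{i\gamma}-\xi_{j\gamma})/\sqrt2$ and $d=\xi_\mt$. We get
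\[ \ip{\lambda(L_ia),\xi_{i\gamma}}=\ip{\lambda(L_ja),\xi_{j\gamma}} .\]
Thus $L_i^*\lambda(L_ia)$ does not depend on $i$. As $\Lambda$ is harmonic, it equals $\lambda(a)$. This establishes \eqref{E:module}.

For a word $\gamma\ne\mt$, equations \eqref{E:toeplitz} and \eqref{E:module} show that
\[ \ip{\Lambda(a)\xi_\gamma,\xi_\mt}=\sum_{|\mu|=|\gamma|}p_\mu\ip{\Lambda(L_\mu a)\xi_\gamma,\xi_\mu}
 =p_\gamma\ip{\lambda(L_\gamma a),\xi_\mt}=0 .\]
Hence $P_\mt\Lambda(a)R_j=0$, and so
\[ \Lambda(a)R_j=\sum_iR_iR_i^*\Lambda(a)R_j=R_j\Lambda(a).\]
Therefore $\Lambda(a)\in\fL_n$.

It remains to show that $\kappa(a):=\lambda(a)-a\lambda(I)$ is zero, because $\xi_\mt$ is separating. We know that $\kappa(I)=0$ and $\kappa(L_ia)=L_i\kappa(a)$. Fix a letter $i$, and decompose $a$ as in \eqref{E:split}. Then
\[ \kappa(a)=L_i\kappa(a_i)+\kappa(a').\]
Since $L_i^*a'=0$, Lemma~\ref{L:orthogonal} shows that $\lambda(a')$ is orthogonal to $\xi_\mt$ and to every $\xi_{i\gamma}$. The range of $a'$ is also orthogonal to these vectors. Consequently
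\[ \ip{\kappa(a),\xi_\mt}=0 \qand \ip{\kappa(a),\xi_{i\gamma}}=\ip{\kappa(a_i),\xi_\gamma}.\]
This holds for every $a$ and every $i$. Induction on the length of $\gamma$ now shows that $\kappa=0$.
\end{proof}

\section{Hochschild cohomology}\label{S:cohomology}

Theorem~\ref{T:harmonic} provides a substitute for an invariant mean. Let $\B(\A,\fL_n)$ denote the space of bounded linear maps from $\A$ into $\fL_n$.

\begin{prop}\label{P:Gamma}
There is a linear contraction $\Gamma:\B(\A,\fL_n)\to\fL_n$ such that for all $a\in\A$ and $y\in\fL_n$:
\begin{enumerate}
\item[(i)] $\Gamma(x\mapsto xy)=y$.
\item[(ii)] $\Gamma(x\mapsto\Lambda(x)y)=\Gamma(\Lambda)y$.
\item[(iii)] $\Gamma(x\mapsto\Lambda(xa))=a\,\Gamma(\Lambda)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a Banach limit, and define $\Lambda_\infty:\A\to\B(\F)$ by
\[ \ip{\Lambda_\infty(a)\xi,\eta}=\LIM_\ell\,\ip{(E^\ell\Lambda)(a)\xi,\eta}.\]
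Then $\|\Lambda_\infty\|\le\|\Lambda\|$. Each $E^\ell\Lambda$ takes values in $\T$, and hence so does $\Lambda_\infty$. The series defining $E$ converges uniformly on bounded sets of maps, so it may be interchanged with the Banach limit. By translation invariance, $\Lambda_\infty$ is harmonic.

Set $\Gamma(\Lambda)=\Lambda_\infty(I)$. That is,
\begin{equation}\label{E:Gamma}
 \Gamma(\Lambda)=\LIM_\ell\sum_{|\mu|=\ell}p_\mu L_\mu^*\Lambda(L_\mu).
\end{equation}
This lies in $\fL_n$ by Theorem~\ref{T:harmonic}. Properties (i) and (ii) can be read off from \eqref{E:Gamma}. The left side of (iii) is $\Lambda_\infty(a)$, which equals $a\Lambda_\infty(I)$ by the same theorem.
\end{proof}

Let $C^m$ be the space of bounded $m$-linear maps from $\A^m$ into $\fL_n$, with $C^0=\fL_n$. The groups $H^m(\A,\fL_n)$ are the cohomology groups for the coboundary
\begin{align*}
 \delta\phi(a_0,\dots,a_m)={}&a_0\phi(a_1,\dots,a_m)+\sum_{i=1}^m(-1)^i\phi(a_0,\dots,a_{i-1}a_i,\dots,a_m)\\
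 &+(-1)^{m+1}\phi(a_0,\dots,a_{m-1})a_m .
\end{align*}
The completely bounded norm of a cochain is defined as in \cite{SS}, using the amplifications modelled on matrix multiplication.

\begin{thm}\label{T:cohomology}
Let $2\le n\le\infty$, and let $\A$ be $\fA_n$ or $\fL_n$. There are linear contractions $h:C^m\to C^{m-1}$ such that
\[ h\delta+\delta h=\id \quad\text{on } C^m \text{ for all } m\ge1 .\]
Hence $H^m(\A,\fL_n)=0$ for all $m\ge1$. Moreover $\|h\phi\|_{cb}\le\|\phi\|_{cb}$, so the completely bounded cohomology vanishes too.
\end{thm}

\begin{proof}
Define
\[ h\phi(a_1,\dots,a_{m-1})=\Gamma\big(x\mapsto\phi(x,a_1,\dots,a_{m-1})\big).\]
Regard $\delta\phi(x,a_1,\dots,a_m)$ as a function of $x$, and apply $\Gamma$. Use Proposition~\ref{P:Gamma}(i) on the first term, (iii) on the second and (ii) on the last. The result is
\begin{align*}
 h\delta\phi(a_1,\dots,a_m)={}&\phi(a_1,\dots,a_m)-a_1\,h\phi(a_2,\dots,a_m)\\
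 &-\sum_{i=1}^{m-1}(-1)^i\,h\phi(a_1,\dots,a_ia_{i+1},\dots,a_m)\\
 &-(-1)^m\,h\phi(a_1,\dots,a_{m-1})a_m .
\end{align*}
This says that $h\delta\phi=\phi-\delta h\phi$.

Each map $L_\mu^*\phi(L_\mu,\cdot,\dots,\cdot)$ has completely bounded norm at most $\|\phi\|_{cb}$. This bound is preserved by the averages and the limit in \eqref{E:Gamma}.
\end{proof}

\begin{rem}
Make $\B(\fL_n,\fL_n)$ a left module by $(a\cdot\Lambda)(x)=\Lambda(xa)$. By (i) and (iii), $\Gamma$ is a module map which splits the canonical imbedding of $\fL_n$. In other words, $\fL_n$ is relatively injective as a left Banach module over itself.
\end{rem}

\section{Stability}\label{S:stable}

The stability of $\fL_n$ now follows from the theorem of Johnson \cite{John} and Raeburn and Taylor \cite{RT}. With a contracting homotopy at hand, their argument reduces to a single fixed point equation, as in Kuranishi's method in deformation theory. We give the details in order to have explicit constants and the completely bounded version.

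\begin{thm}\label{T:stable}
Let $2\le n\le\infty$ and $\ep<1/6$. Let $\times$ be an associative bilinear product on $\fL_n$ such that $\omega(a,b)=a\times b-ab$ satisfies $\|\omega\|\le\ep$. Then there is an algebra isomorphism
\[ \theta:(\fL_n,\times)\to\fL_n \quad\text{with}\quad \|\theta-\id\|\le2\ep .\]
If $\|\omega\|_{cb}\le\ep$, then $\|\theta-\id\|_{cb}\le2\ep$.

For such a product on $\fA_n$, the same estimates hold for an isomorphism $\theta$ of $(\fA_n,\times)$ onto a closed subalgebra of $\fL_n$.
\end{thm}

\begin{proof}
We treat both algebras at once. For $\phi\in C^1$, define $F(\phi)\in C^2$ by
\[ F(\phi)(a,b)=\omega(a,b)+\phi(\omega(a,b))-\phi(a)\phi(b).\]
On the ball $\|\phi\|\le2\ep$, we have
\[ \|F(\phi)\|\le\ep+6\ep^2\le2\ep \qand \|F(\phi)-F(\psi)\|\le5\ep\|\phi-\psi\| .\]
So the iterates of $\phi\mapsto hF(\phi)$, starting from $0$, converge to a fixed point $\phi$ in this ball. If $\|\omega\|_{cb}\le\ep$, the first estimate is also valid for the completely bounded norm. Then every iterate has completely bounded norm at most $2\ep$, and so does $\phi$.

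Let $\theta=\id+\phi$, and let
\[ \Xi(a,b)=\theta(a\times b)-\theta(a)\theta(b).\]
Multiplying out shows that $\Xi=F(\phi)-\delta\phi$. By Theorem~\ref{T:cohomology} and $\delta^2=0$,
\[ \Xi=F(\phi)-\delta hF(\phi)=h\delta F(\phi)=h\delta\Xi .\]
On the other hand, the associativity of the two products gives
\[ \theta(a)\Xi(b,c)-\Xi(a\times b,c)+\Xi(a,b\times c)-\Xi(a,b)\theta(c)=0 .\]
Subtracting this from $\delta\Xi(a,b,c)$, we obtain
\[ \delta\Xi(a,b,c)=-\phi(a)\Xi(b,c)+\Xi(\omega(a,b),c)-\Xi(a,\omega(b,c))+\Xi(a,b)\phi(c).\]
Therefore $\|\Xi\|\le\|\delta\Xi\|\le6\ep\|\Xi\|$, which forces $\Xi=0$.

Thus $\theta$ is a homomorphism. Since $\|\phi\|<1$, it is bounded below, and it is invertible when $\A=\fL_n$.
\end{proof}

To apply this to operator algebras, we need to know that almost complete isometries are almost multiplicative. Results of this kind are the starting point of \cite{RR}. A routine compactness argument is enough for our purposes. It uses the non-commutative Banach--Stone theorem \cite[Theorem~4.5.13]{BLM}: a surjective complete isometry between unital operator algebras has the form $u\pi(\cdot)$, where $\pi$ is a unital isomorphism and $u$ is an invertible element of the target algebra with $\|u\|=\|u^{-1}\|=1$.

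\begin{lem}\label{L:almost}
For every $\eta>0$, there is an $\ep>0$ with the following property. If $T$ is a linear isomorphism between unital operator algebras with $\|T\|_{cb},\|T^{-1}\|_{cb}\le1+\ep$, then $u=T(1)$ is invertible, $\|u^{-1}\|\le1+\eta$, and
\[ (a,b)\mapsto T(a)u^{-1}T(b)-T(ab)\]
has completely bounded norm at most $\eta$.
\end{lem}

\begin{proof}
The hypothesis passes to the matrix amplifications of $T$. So it suffices to prove the lemma with the ordinary norm of this bilinear map. If that fails for some $\eta$, choose counterexamples $T_k$ for $\ep=1/k$. Their ultraproduct along a free ultrafilter is a surjective complete isometry of unital operator algebras, and so has the form $u\pi(\cdot)$. Hence along the ultrafilter, the elements $T_k(1)$ are invertible, the norms of their inverses tend to $1$, and the norms of the bilinear maps tend to $0$. This contradicts the choice of $T_k$.
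\end{proof}

\begin{cor}\label{C:amir}
For every $\eta>0$, there is an $\ep>0$, independent of $n$, such that the following holds. If $\B$ is a unital operator algebra and there is a linear isomorphism $T:\fL_n\to\B$ with $\|T\|_{cb}\|T^{-1}\|_{cb}<1+\ep$, then there is an algebra isomorphism $\pi:\fL_n\to\B$ with $\|\pi\|_{cb}\|\pi^{-1}\|_{cb}<1+\eta$.
\end{cor}

\begin{proof}
Normalize so that $\|T\|_{cb}=1$. By Lemma~\ref{L:almost}, when $\ep$ is small, $u=T(I)$ is invertible and the associative product
\[ a\times b=T^{-1}\big(T(a)u^{-1}T(b)\big)\]
is as close as we wish to the product of $\fL_n$ in the completely bounded norm. The map $a\mapsto u^{-1}T(a)$ is an algebra isomorphism of $(\fL_n,\times)$ onto $\B$. With $\theta$ as in Theorem~\ref{T:stable}, set $\pi(a)=u^{-1}T(\theta^{-1}(a))$. Then $\|\pi\|_{cb}\|\pi^{-1}\|_{cb}$ tends to $1$ as $\ep$ tends to $0$, uniformly in $n$, $\B$ and $T$.
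\end{proof}

\section{Further applications}\label{S:further}

In this section, $2\le n<\infty$.

\subsection*{Spatial perturbations}
When the perturbed algebra acts on Fock space, the isomorphism is a similarity. The proof uses three results from dilation theory.
\begin{enumerate}
\item[(a)] If $\rho$ is a unital completely bounded representation of an operator algebra, then $W\rho(\cdot)W^{-1}$ is completely contractive for some invertible $W$ with $\|W\|\,\|W^{-1}\|\le\|\rho\|_{cb}$ \cite[Theorem~9.1]{Paul}.
\item[(b)] Every row contraction is the compression of a row isometry to a coinvariant subspace \cite{Fra,Bun,Pop1}.
\item[(c)] Let $(T_i)$ be the compression of a row isometry $(V_i)$ on $\K$ to a coinvariant subspace $\M$. If $X:\F\to\M$ satisfies $T_iX=XL_i$ for all $i$, then there is an operator $\Psi:\F\to\K$ with $V_i\Psi=\Psi L_i$, $P_\M\Psi=X$ and $\|\Psi\|=\|X\|$. This is a case of Popescu's commutant lifting theorem \cite{Pop1}.
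\end{enumerate}

\begin{thm}\label{T:spatial}
Let $\Phi:\fL_n\to\B(\F)$ be a linear map whose range $\B$ is an algebra. Suppose that $\|\Phi-\id\|_{cb}\le\ep$, where $0<\ep\le1/80$. Then
\[ \B=S\fL_nS^{-1} \quad\text{for some $S$ with}\quad \|S-I\|\le30\ep .\]
\end{thm}

\begin{proof}
The product $a\times b=\Phi^{-1}(\Phi(a)\Phi(b))$ satisfies
\[ \|\omega\|_{cb}\le\frac{3\ep+\ep^2}{1-\ep}\le4\ep .\]
Let $\theta$ be given by Theorem~\ref{T:stable}. Then $\pi=\Phi\theta^{-1}$ is an algebra isomorphism of $\fL_n$ onto $\B$, and
\[ \|\pi-\id\|_{cb}\le\|\Phi-\theta\|_{cb}\|\theta^{-1}\|_{cb}\le\frac{9\ep}{1-8\ep}\le10\ep=:\eta .\]
The idempotent $\pi(I)$ is invertible, so it equals $I$. Hence
\[ \rho(a)=\begin{bmatrix}\pi(a)&\eta^{-1}(\pi(a)-a)\\0&a\end{bmatrix}\]
is a unital representation on $\H=\F\oplus\F$ with $\|\rho\|_{cb}\le3$.

Take $W$ as in (a), and put $\rho_0=W\rho(\cdot)W^{-1}$ and $Q=\begin{bmatrix}0&I\end{bmatrix}W^{-1}$. Since $Q\rho_0(a)=aQ$, the space $\M=(\ker Q)^\perp$ is coinvariant for $\rho_0$. Also $Q$ has a right inverse of norm at most $\|W\|$. So $X=(Q|_\M)^{-1}$ has norm at most $\|W\|$, and
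\[ P_\M\rho_0(L_i)X=XL_i .\]
Use (b) to coextend $(\rho_0(L_i))$ to a row isometry on $\K\supset\H$, and use (c) to lift $X$ to $\Psi$. Then $Z=W^{-1}P_\H\Psi$ satisfies
\[ \rho(L_i)Z=ZL_i, \qquad \begin{bmatrix}0&I\end{bmatrix}Z=QX=I \qand \|Z\|\le3 .\]
Let $Y$ be the first entry of the column $Z$, and set $S=I+\eta Y$. Then $\|S-I\|\le30\ep<1$. The first row of the intertwining relation becomes $\pi(L_i)S=SL_i$.

So $\sigma(a)=S^{-1}\pi(a)S$ is a homomorphism which fixes the polynomials. As $n$ is finite, for each $k$ we can write any $a\in\fL_n$ as a polynomial plus a finite sum $\sum_{|\mu|=k}L_\mu a_\mu$ with $a_\mu\in\fL_n$. Therefore the range of
\[ \sigma(a)-a=\sum_{|\mu|=k}L_\mu(\sigma(a_\mu)-a_\mu)\]
is orthogonal to $\F_\ell$ for all $\ell<k$. Since $k$ is arbitrary, $\sigma=\id$.
\end{proof}

\subsection*{Automorphisms}
If $\alpha:\A\to\fL_n$ is a bounded homomorphism, then parts (iii) and (ii) of Proposition~\ref{P:Gamma} show that
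\begin{equation}\label{E:intertwine}
 a\,\Gamma(\alpha)=\Gamma\big(x\mapsto\alpha(x)\alpha(a)\big)=\Gamma(\alpha)\,\alpha(a) \qforal a\in\A .
\end{equation}
Thus $\alpha$ is implemented by an element of $\fL_n$ whenever $\Gamma(\alpha)$ is invertible.

The theorem of Davidson and Pitts \cite[Section~4]{DP2} says the following. Every automorphism of $\fL_n$ is norm continuous. There is a homomorphism of $\Aut(\fL_n)$ onto the group $\Aut(\bB_n)$ of conformal automorphisms of the ball, and it has a section consisting of unitarily implemented automorphisms. Its kernel consists of the automorphisms which act trivially modulo the weakly closed commutator ideal. These are the quasi-inner automorphisms. In particular, if $\alpha$ is quasi-inner, then $(\alpha(L_i)-L_i)\xi_\mt$ is orthogonal to $\F_0$ and $\F_1$.

\begin{cor}\label{C:inner}
Every quasi-inner automorphism of $\fL_n$ is inner. Hence the outer automorphism group of $\fL_n$ is $\Aut(\bB_n)$, and every automorphism of $\fL_n$ is a similarity.
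\end{cor}

\begin{proof}
Let $\alpha$ be quasi-inner. The lowest order term of $\alpha(L_\mu)$ is $L_\mu$, so
\[ \ip{L_\mu^*\alpha(L_\mu)\xi_\mt,\xi_\mt}=1 \]
for every word $\mu$. By \eqref{E:Gamma}, $y=\Gamma(\alpha)$ has constant term $1$. The same is true of $z=\Gamma(\alpha^{-1})$. By \eqref{E:intertwine},
\[ ay=y\alpha(a) \qand \alpha(a)z=za \qforal a\in\fL_n .\]
It follows that $yz$ and $zy$ are central, and hence scalar. Comparing constant terms gives $yz=zy=I$. Thus $\alpha(a)=y^{-1}ay$. The remaining statements follow from the theorem of Davidson and Pitts.
\end{proof}

\end{document}
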